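\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\B}{\mathcal B}
\newcommand{\Rp}{\mathbf R^+}

\title{Positive Einstein four-manifolds with $\chi<3|\tau|$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every sufficiently large $k$ we construct an Einstein metric of positive scalar curvature on a closed four-manifold homeomorphic to $k\CP\#(2k+4)\CPb$.
\end{abstract}
\maketitle

{\footnotesize\noindent\textit{Key words:} Einstein metrics; four-manifolds; gravitational instantons; gluing.

\noindent\textit{Mathematics subject classification:} Primary 53C25; 53C21.}

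\section{Introduction}

Which closed four-manifolds carry an Einstein metric of positive scalar curvature is one of the basic questions about Einstein manifolds \cite{Besse}. The classical restriction is the Hitchin--Thorpe inequality $2\chi\geq 3|\tau|$ between the Euler characteristic and the signature. For a long time the only simply connected examples were the sphere and the del Pezzo surfaces (Tian \cite{Tian}, Chen, LeBrun and Weber \cite{CLW}). This changed with the recent works of Ozuch \cite{Ozuch}, Li and Sun \cite{LiSun}, Broder and Lafuente \cite{BL}, and Chu and Stern \cite{CS}, who found infinitely many examples, all of them toric, that is, invariant under a two-torus. In particular, Ozuch obtained such metrics on $k\CP\#(2k+1)\CPb$, where $\chi=3|\tau|$. In the toric case the Hitchin--Thorpe inequality can be strengthened \cite{BL}, and the diffeomorphism types that occur have been classified \cite{LiSun}.

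The region between the line $\chi=3|\tau|$ and the Hitchin--Thorpe line, on the other hand, has remained almost empty. To our knowledge, the only simply connected positive Einstein manifolds known in it are the five del Pezzo surfaces $\CP\#l\,\CPb$, $4\leq l\leq 8$. It is natural to ask whether $\chi\geq 3|\tau|$ holds with finitely many exceptions. Our aim is to show that it does not.

\begin{theorem}\label{main}
For every sufficiently large integer $k$ there is a closed simply connected Riemannian four-manifold $(M,g)$ such that $\Ric(g)=g$ and $M$ is homeomorphic to
\[
k\CP\#(2k+4)\CPb .
\]
In particular $3|\tau(M)|=\chi(M)+6$.
\end{theorem}

We do not identify the smooth structure of $M$, and we do not know whether $3|\tau|-\chi$ can be arbitrarily large.

Let us describe the proof. We first build an Einstein manifold $W$ with a circle action whose orbits are very short. It is obtained from a circle bundle over a punctured three-sphere by inserting Taub--NUT and Taub-bolt instantons along a fine lattice in a torus, and it satisfies $\chi=3|\tau|$. A finite quotient of $W$ has exactly four singular points, of type $\mathbb R^4/\{\pm1\}$, and $M$ is obtained by replacing them with Eguchi--Hanson spaces.

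Biquard \cite{B1} showed that this last step is obstructed, unless the block $\Rp$ of the curvature operator is degenerate at the singular points. Our singular points lie on a torus which is almost flat and totally geodesic, so one eigenvalue of $\Rp$ is exponentially small in $k$. The main new point is that this eigenvalue is nevertheless strictly positive, because of the exponentially small effect of the lattice. It can then be balanced against the obstruction of the next order, found in \cite{B2}, by choosing the size of the Eguchi--Hanson spaces.

Several ingredients are borrowed. Gluing instantons into a collapsing circle bundle follows the hyperk\"ahler constructions of Foscolo \cite{Foscolo} and of Hein, Sun, Viaclovsky and Zhang \cite{HSVZ}. Our model metrics on solid tori are the positive analogues of those in Anderson's Dehn filling \cite{Anderson}. Forces are computed by the surface integral method of Einstein, Infeld and Hoffmann \cite{EIH}.

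The paper is organized in the following way. In Section \ref{approx} we construct approximate solutions on $W$, and in Section \ref{modulo} we correct them modulo finitely many obstructions. In Section \ref{axis} we estimate the curvature at the singular points. In Section \ref{eh} we compute the two obstructions on the Eguchi--Hanson space, and in Section \ref{proof} we prove Theorem \ref{main}. An appendix determines the kernel of the Lichnerowicz Laplacian on the two instantons.

\section{Approximate solutions}\label{approx}

Let $\ell=1/k$ and $m=2\lceil k/2\rceil$. Constants are independent of $k$, and $o(1)$ refers to $k\to\infty$. An estimate $O(\cdot)$ includes the corresponding estimates for derivatives at the length scale under discussion.

We write $\Delta=\operatorname{div}\nabla$ on functions, and
\[
\B_g=\delta_g+\tfrac12 d\tr_g,\qquad P_g=\B_g\delta_g^*=\tfrac12(\nabla^*\nabla-\Ric),\qquad L_g=\tfrac12\Delta_L-1 .
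\]
The operator $L_g$ is the linearization of $h\mapsto \Ric(g+h)-(g+h)+\delta^*_{g+h}\B_gh$. If $\Ric(g)=g$, then $\B L=P\B$ and $L\delta^*=\delta^*P$.

\subsection{The building blocks}
Let
\[
a(r)=\tfrac{2}{\sqrt3}\sin\left(\tfrac{\sqrt3 r}{2}\right)\cos^{-1/3}\left(\tfrac{\sqrt3 r}{2}\right),\qquad b(r)=\cos^{2/3}\left(\tfrac{\sqrt3 r}{2}\right).
\]
If $y$ has period $2\pi$, the \emph{Kottler metric} $dr^2+a^2dy^2+b^2g_{\mathbb R^2}$ is smooth at $r=0$ and satisfies $\Ric=g$. At $r=0$ the blocks $\mathbf R^\pm$ of its curvature operator have eigenvalues $0,\frac12,\frac12$. The smallest eigenvalue nearby is
\begin{equation}\label{small}
-(b'/b)^2=-r^2/4+O(r^4).
\end{equation}

For $\mu\in\{1,\frac54\}$ let $R_0=\sqrt{\mu^2-1}$, and consider on $R>R_0$ the metric
\[
Ve^2+V^{-1}\left(dR^2+(R^2-R_0^2)g_{S^2}\right),\qquad V=\frac{R^2-R_0^2}{(R+\mu)^2-1},
\]
where $e$ is the standard connection form of period $8\pi$ on a Hopf bundle, of either sign. Its completion is smooth and Ricci-flat. For $\mu=1$ it is Taub--NUT, where the circle fixes a point. For $\mu=\frac54$ it is Taub-bolt \cite{Page}, where the circle fixes a two-sphere.

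Regard $R$ as the radius in $\mathbb R^3$, with coordinates $X,Y,Z$, and put
\[
g_E=e^2+dX^2+dY^2+dZ^2,\qquad J=2(-e^2+dX^2+dY^2+dZ^2).
\]
After multiplying lengths by $n$, the instanton is $g_E+\mu nR^{-1}J+O(n^2R^{-2})$. The three coordinates extend to smooth harmonic functions $f_1,f_2,f_3$, whose Hessians are linearly independent and $O(R^{-2})$. The following is proved in the appendix.

\begin{lemma}\label{kernel}
On either instanton, a symmetric tensor $H=O(R^{-1/2})$ with $\Delta_LH=0$ is a linear combination of the $\nabla^2f_i$.
\end{lemma}

\subsection{Two solid tori and a lattice}
We use eight parameters $r_\pm,c_\pm,u_\pm,w,\nu$, and a point $s=(s_1,s_2)\in[\frac\pi2,\frac{3\pi}2]\times[-1,1]$. Write $S^3$ as the set of $(r,x,y)$, with $0\leq r\leq r_-+r_+$ and $x,y$ modulo $2\pi$. The $y$-circle collapses at $r=0$ (the \emph{left core}), and the $x$-circle at the other end (the \emph{right core}). Put
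\[
X=c_-x,\qquad Y=a(r_-)y,\qquad Z=r-r_-.
\]
Let $\Gamma$ be the subgroup of order $mk$ of the $(x,y)$-torus generated by $(2\pi/m,\pi)$ and $(0,2\pi/k)$. The \emph{bolt sites} are the points of $\Gamma$ in $Z=0$. The \emph{nut sites} are the points of $\Gamma+(0,s_1\ell)$ in $Z=s_2\ell$.

Let $n=2\pi\nu c_-a(r_-)/(mk)$. For the flat metric in $X,Y,Z$, let $\varphi$ be the periodic harmonic function with a pole $n/R$ at each bolt site such that $\varphi+\nu|Z|$ decays exponentially. Let $\tilde\varphi$ be its translate with poles at the nut sites, and set
\[
\Phi=\tilde\varphi+\tfrac54\varphi,\qquad \Psi=\tilde\varphi-\varphi .
\]
As $Z/\ell\to\pm\infty$, $\Psi$ tends to a constant and $\Phi$ is asymptotic to $\Phi_\pm=\mp\nu(\frac94Z-s_2\ell)$. For $|Z|\geq2\ell$, Fourier expansion gives $-2*d\Psi=dA$, where $A$ is coclosed, has no $dZ$ component, and has zero mean on each torus. Both $A$ and $\Phi-\Phi_\pm$ are $O(\ell e^{-c|Z|/\ell})$. We cut them off at a small fixed distance from $Z=0$, without changing notation.

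The resulting closed two-form on $S^3$ minus the sites has flux $\pm8\pi n$ around each site. It therefore equals $4n\,d\theta$, where $\theta$ is a connection form of period $2\pi$ on a circle bundle. Put $e=4n\theta+u_-dX$ and $\tilde r=r_-+r_+-r$, and define
\begin{align*}
g_-&=dr^2+a(r)^2dy^2+\frac{b(r)^2}{b(r_-)^2}\left(e^2+dX^2\right),\\
g_+&=d\tilde r^2+a(\tilde r)^2(dx+4nu_+\theta)^2+\frac{b(\tilde r)^2}{b(r_+)^2}\left(w^2(4n\theta)^2+c_+^2dy^2\right).
\end{align*}
These are Kottler metrics wherever $\theta$ is flat. Call a constant combination of $e^2$, $e\,dX$, $dX^2$ and $dY^2$ \emph{tangential}. There are tangential tensors $\alpha,\beta$ such that
\begin{equation}\label{mismatch}
g_+-g_--(\Phi_+-\Phi_-)J=\alpha+\beta Z+(\text{affine function of }Z)\,dZ^2+O(Z^2).
\end{equation}

We can use $(\alpha,\beta)$ in place of the eight parameters. Indeed, let $T_\pm=\tan(\sqrt3r_\pm/2)$. For $s_2\ell=u_\pm=0$, the equation $\alpha=0$ says that $w=1$ and $c_\pm=a(r_\mp)$, and then
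\begin{gather*}
\sqrt3\,\beta_{ee}=2T_++2T_--9\sqrt3\,\nu,\\
\sqrt3(\beta_{ee}+\beta_{XX})=T_+-\frac3{T_+}+4T_-,\qquad
\sqrt3(\beta_{ee}+\beta_{YY})=T_--\frac3{T_-}+4T_+ .
\end{gather*}
These vanish for $T_\pm^2=3/5$ and a unique $\nu>0$, and there the last two expressions have Jacobian $20$ in $T_\pm$. The derivative of $(\alpha_{eX},\beta_{eX})$ in $(u_+,u_-)$ is invertible because $a'/a\neq b'/b$. So the inverse function theorem applies. From now on the parameter is $p=(\alpha,\beta,s)$, in the ten-dimensional box $\mathcal P$ given by
\[
|\alpha_{ij}|\leq\ell,\qquad |\beta_{ij}|\leq\ell^{1/8},\qquad s\in[\tfrac\pi2,\tfrac{3\pi}2]\times[-1,1].
\]
The eight original parameters then converge as $k\to\infty$, and $n$ is comparable to $\ell^2$.

Let $\kappa$ be a fixed smooth function of $Z/\ell$, equal to $0$ for $Z\leq2\ell$ and to $1$ for $Z\geq3\ell$. Away from the sites set
\[
g_a=(1-\kappa)\left(g_-+(\Phi-\Phi_-)J\right)+\kappa\left(g_++(\Phi-\Phi_+)J\right).
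\]
In a radial gauge around a site, $e$ differs from the connection form of the instanton of size $n$ by $O(R)$. Thus $g_a$ differs from that instanton by $O(\ell)$ on $\ell^{3/2}\leq R\leq2\ell^{3/2}$. We interpolate there, inserting Taub--NUT at the nut sites and Taub-bolt at the bolt sites. This gives a closed manifold $(W,g_a)$ with an isometric circle action.

\subsection{Symmetries}
Since the punctured sphere is simply connected, the maps
\[
(x,y)\mapsto(x+2\pi/m,\,y+\pi),\qquad (x,\,y+2\pi/k),\qquad (-x,\,y)
\]
lift to isometries $\sigma_1,\sigma_2,\sigma_3$ of $W$, the first two preserving $\theta$ and the third reversing it. Choose the lifts so that $\sigma_1^2$ rotates the fibers over the right core by $4\pi/m$, and $\sigma_2$ fixes the torus $\mathbb T$ lying over the left core. Let $\sigma_4$ be the rotation of the fibers by $\pi$.

On $\mathbb T$, the map $\sigma_1$ is a translation and $\sigma_3$ has differential $-1$. Hence $\sigma_3\sigma_1\sigma_3=\sigma_1^{-1}$, and $\sigma_2,\sigma_4$ are central in the finite group $G$ generated by the $\sigma_i$. This group preserves orientation.

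The subgroup $D=\langle\sigma_1^2,\sigma_1\sigma_3\rangle$ is normal in $G$ and has order $m$. Its subgroup $\langle\sigma_1^2\rangle$ acts freely. Each of its other $m/2$ elements is an involution with four isolated fixed points, lying in $\mathbb T$ over points where $\cos mx=-1$. Thus $W/D$ has four singular points of type $\mathbb R^4/\{\pm1\}$, which $G$ permutes transitively.

\emph{All tensors on $W$ will be $G$-invariant.} As $p$ varies, the manifolds $W$ form an equivariantly trivial bundle over $\mathcal P$, so continuity in $p$ makes sense.

\subsection{The error}
Let $\rho$ be a smooth invariant function comparable to $\ell^2$ plus the distance to the sites. Define
\[
\|T\|_{j,i}=\sup\,(\rho/\ell)^{1/2}\rho^{i}\,|T|_j .
\]
Here $|T|_j$ is the scale invariant $C^{j,1/2}$ norm on a ball of radius $c\rho$, computed after unwrapping the circle fibers where they are short. Primes on expressions involving $\kappa$ denote $\partial_Z$.

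\begin{proposition}\label{error}
Uniformly on $\mathcal P$,
\[
\left\|\Ric(g_a)-g_a+\tfrac12\big(\kappa(\alpha+\beta Z)\big)''+\tfrac12\big(\kappa\tr(\alpha+\beta Z)\big)''dZ^2\right\|_{0,2}\leq C\ell^{5/4}.
\]
\end{proposition}

\begin{proof}
The term $g_a$ contributes $O(\ell^2)$ on $|Z|\leq3\ell$, and the instantons are Ricci-flat. In the interpolation region, $\rho^2\Ric=O(\ell)$ and $(\rho/\ell)^{1/2}=O(\ell^{1/4})$.

On the rest of $|Z|\leq3\ell$, the metric is, in a local gauge, a perturbation of size $O(\ell^2/\rho)$ of a flat one. Quadratic terms contribute $O((\rho/\ell)^{1/2}\ell^4\rho^{-2})=O(\ell^{5/4})$. The linearized Ricci tensor annihilates $\Phi J$ and the connection term, because $\Phi$ and $\Psi$ are harmonic. It also annihilates affine tensors and tensors $f(Z)dZ^2$. By (\ref{mismatch}), what remains is the linearized Ricci tensor of $\kappa(\alpha+\beta Z)$, which we have subtracted, and a bounded term.

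On $|Z|\geq3\ell$, the metric is a Kottler metric plus a term $O(\ell e^{-c|Z|/\ell})$ whose linear part solves the flat linearized equation before the cutoff. The error there is $O((1+|Z|/\ell)e^{-c|Z|/\ell})$ at scale $\ell$, and contributes $O(\ell^2)$.
\end{proof}

\section{Einstein metrics modulo obstructions}\label{modulo}

\subsection{The linear problem}
On each instanton fix a nonzero radial bump function $\phi\geq0$. Transplant $\phi\nabla^2f_2$ and $\phi\nabla^2f_3$ to all sites of that type, keeping their pointwise norms. This gives four tensors $\Theta_1,\dots,\Theta_4$.

Let $\mathbf c=(\hat\alpha,\hat\beta,c_1,c_2,c_3)\in\mathbb R^{16}$, where $\hat\alpha,\hat\beta$ are tangential, $c_1,c_2\in\operatorname{span}(dY,dZ)$, and $c_3\in\mathbb R^4$. Put
\[
\mathcal O(\mathbf c)=\tfrac12\big(\kappa(\hat\alpha+\hat\beta Z/\ell)\big)''+(\kappa Z/\ell)''\,dZ\cdot c_2+\ell^{-9/2}\sum_i c_3^i\Theta_i .
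\]

On each of the two Kottler pieces, call a tensor \emph{homogeneous} if it is invariant under $\sigma_3$ and under translations in $\theta,x,y$. Let $\mathcal K$ and $\mathcal V$ be the spaces of smooth homogeneous solutions of $Lh=0$ and $P\xi=0$. The Dirichlet problem is uniquely solvable in a thin tube around the core, and solutions extend by an ordinary differential equation. Counting homogeneous components gives $\dim\mathcal K=6$ and $\dim\mathcal V=2$.

The space $\mathcal V$ is spanned by the Killing form $\partial_y^\flat$ and by $df$, where $f\neq0$ is radial and $\Delta f+2f=0$. The map $\B:\mathcal K\to\mathcal V$ is onto: it sends $fg$ to $df$, and $\delta^*\xi$ to $\partial_y^\flat$ when $P\xi=\partial_y^\flat$.

On each piece fix a band where $g_a$ is exactly Kottler. Let $\pi$ and $\pi'$ be the projections onto $\mathcal V$ and $\mathcal K\cap\ker\B$ for the averaged $L^2$ products on these bands. Let $\Pi h\in\mathbb R^{16}$ consist of $\ell^{-1/2}\pi\B h$ and $\ell^{-1/2}\pi'h$ for both pieces, together with the averages of $\ell^{1/2}\langle h,\Theta_i\rangle$ over the supports of the $\Theta_i$.

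\begin{proposition}\label{linear}
For large $k$ the operator
\[
(h,\mathbf c)\longmapsto\left(L_{g_a}h+\delta^*(\kappa'c_1)+\mathcal O(\mathbf c),\ \Pi h\right),
\]
with norms $\|h\|_{2,0}+|\mathbf c|$ on its domain and $\|\cdot\|_{0,2}+|\cdot|$ on its target, has a uniformly bounded inverse. The same holds on circle invariant tensors.
\end{proposition}

\begin{proof}
The index is zero, so an a priori estimate suffices. Suppose that along a sequence $k\to\infty$ we have $\|h\|_{2,0}+|\mathbf c|=1$ while the images tend to zero. We pass to subsequences and take weighted limits of $h$ at each scale. At scales much larger than $\ell^2$ the limits are constant along the fibers. At scales much larger than $\ell$ they are also invariant under translations in $x$ and $y$.

(i) At scale $\ell^2$ we obtain $H=O(R^{-1/2})$ on an instanton, with $\Delta_LH$ a combination of the $\phi\nabla^2f_i$. Pairing with the $\nabla^2f_i$ shows that $c_3\to0$. Then $H=0$ by Lemma \ref{kernel}, the reflection symmetry in $X$, and $\Pi h\to0$.

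(ii) Between the scales $\ell^2$ and $\ell$, the components of the limit are harmonic on $\mathbb R^3\setminus\{0\}$ and $O(R^{-1/2})$. Hence they vanish.

(iii) At scale $\ell$ the limit $H$ is periodic, has removable singularities at the sites, and tends to zero as $Z\to\pm\infty$. Its average over the tori differs from
\[
\kappa(\hat\alpha+\hat\beta Z)+2\kappa\,dZ\cdot(c_1+c_2Z)
\]
by an affine function of $Z$. The decay at $-\infty$ shows that this function is zero, and the decay at $+\infty$ then gives $\hat\alpha=\hat\beta=c_1=c_2=0$. So $H$ is harmonic, and $H=0$.

(iv) Between the scales $\ell$ and $1$, the limit is affine in $Z$ on a half line and $O(|Z|^{-1/2})$. Hence it vanishes.

(v) At scale $1$ the limit lies in $\mathcal K$ and is annihilated by $\pi\B$ and $\pi'$. Hence it vanishes.

Thus $\mathbf c\to0$ and $\sup(\rho/\ell)^{1/2}|h|\to0$, which contradicts the Schauder estimates.
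\end{proof}

Let $\mathbf c^0=(\alpha,\ell\beta,\frac12\tr\alpha\,dZ,\frac\ell2\tr\beta\,dZ,0)$.

\begin{proposition}\label{nonlinear}
There are smooth circle invariant metrics $\bar g=g_a+h$ and vectors $\bar{\mathbf c}$, depending continuously on $p\in\mathcal P$, such that
\begin{equation}\label{eq}
\Ric(\bar g)-\bar g+\delta^*_{\bar g}\bar\xi+\mathcal O(\bar{\mathbf c})=0,\qquad \bar\xi=\B_{g_a}h+\kappa'\bar c_1,\qquad \pi\bar\xi=0,
\end{equation}
and $\|h\|_{2,0}+|\bar{\mathbf c}-\mathbf c^0|\leq C\ell^{5/4}$.
\end{proposition}

\begin{proof}
We solve the first equation together with $\Pi h=0$. By Proposition \ref{error}, the error at $(0,\mathbf c^0)$ is $O(\ell^{5/4})$. We have $|h|_2\leq C\ell^{-1/2}\|h\|_{2,0}$. Hence, on the ball of radius $\ell$ about $(0,\mathbf c^0)$, the derivative differs from the operator of Proposition \ref{linear} by $O(\ell^{1/2})$. The contraction principle gives a unique solution in this ball, and it is smooth by ellipticity.
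\end{proof}

\subsection{The remaining equations}
Let $S$ be the preimage of the Euclidean sphere of radius $\ell/2$ about a nut site, with unit normal $\mathbf n$. For a symmetric tensor $T$, let $F(T)\in\mathbb R^2$ be the average over $S$ of
\[
\left(T-\tfrac12(\tr_{g_E}T)g_E\right)(\partial_i,\mathbf n),\qquad i=Y,Z.
\]
The next lemma will allow us to remove the gauge term and the obstructions $c_2,c_3$ by the Bianchi identity.

\begin{lemma}\label{vector}
For every one-form $\xi$ and every $\mathbf c$,
\begin{align*}
\|\xi\|_{2,1}+|c_2|+|c_3|\leq C\Big(&\|\B_{\bar g}(\delta_{\bar g}^*\xi+\mathcal O(\mathbf c))\|_{0,3}+|\hat\alpha|+|\hat\beta|\\
&+\ell^{-1/2}|\pi\xi|+\ell^2|F(\delta_{\bar g}^*\xi)|\Big).
\end{align*}
\end{lemma}

\begin{proof}
We argue as in Proposition \ref{linear}; the metrics $\bar g$ have the same limits as $g_a$. In case (i) the limit $\xi$ is $O(R^{-3/2})$. Pairing the equation with the bounded harmonic forms $df_j$ gives $\sum_i c_3^i\int\phi\langle\nabla^2f_i,\nabla^2f_j\rangle=0$. So $c_3=0$, and $\xi=0$ by the maximum principle. Cases (ii), (iv) and (v) are as before.

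In case (iii) the limit may have simple poles at the sites. The coefficient of the pole at a nut site is a multiple of $F(\delta^*\xi)$, so it vanishes. The torus average of $\xi$ is then $-(\kappa Z)'c_2+v|Z|$ plus an affine function, where $v$ is a nonzero multiple of the coefficient at a bolt site. Decay at both ends gives $v=0$ and $c_2=0$, and hence $\xi=0$.
\end{proof}

Define $\mathcal G:\mathcal P\to\mathbb R^{10}$ by $\mathcal G(p)=(\hat\alpha,\hat\beta,F(\Ric(\bar g)-\bar g))$, where $\hat\alpha,\hat\beta$ are taken from $\bar{\mathbf c}$. Since $\B_{\bar g}(\Ric(\bar g)-\bar g)=0$, the lemma gives
\begin{equation}\label{gauge}
\|\bar\xi\|_{2,1}+|\bar c_2|+|\bar c_3|\leq C|\mathcal G(p)|.
\end{equation}
In particular, $\bar g$ is Einstein and $\bar\xi=0$ when $\mathcal G(p)=0$.

\begin{proposition}\label{faces}
For large $k$, each component of $\mathcal G$ is at least $\ell^2$ on the face of $\mathcal P$ where the corresponding parameter is largest, and at most $-\ell^2$ on the opposite face.
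\end{proposition}

\begin{proof}
For the first eight components this follows from $(\hat\alpha,\hat\beta)=(\alpha,\ell\beta)+O(\ell^{5/4})$.

Near $S$ write $\bar g=V\bar e^2+V^{-1}\gamma$, where $\bar e-e$ is basic, and let $\omega=V^2*_\gamma d\bar e$. The Kaluza--Klein formulas \cite{Geroch} show that, up to $o(1)$, $F(\Ric(\bar g)-\bar g)$ is the averaged flux of
\[
\Ric(\gamma)-\tfrac12\mathrm{Scal}(\gamma)\gamma-\tfrac12(dV^2-\omega^2)+\tfrac14(|dV|^2-|\omega|^2)\gamma .
\]
Up to $O(\ell^{5/4})$, the metric $\gamma$ is flat plus an affine tensor of size $O(\ell)$. Its Einstein tensor has flux $o(1)$: the linear part has no flux through a closed surface, and the quadratic part is constant up to $O(\ell^{1/4})$.

The choice of $\nu$ gives $dV=-2d\Phi+o(1)$, and we have $\omega=-2d\Psi+o(1)$. If $u=c/R+u_0$ with $u_0$ harmonic, the flux of $du^2-\frac12|du|^2g_{\mathbb R^3}$ through a sphere about the origin is $-4\pi c\nabla u_0(0)$. The regular part of $\tilde\varphi$ has zero gradient at its pole, by symmetry. Therefore
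\[
F(\Ric(\bar g)-\bar g)=18\,n\ell^{-2}(\partial_Y\varphi,\partial_Z\varphi)+o(1),
\]
with the derivatives evaluated at the nut site.

To find their signs, write $\nabla\varphi$ as the time integral of the gradient of the periodic heat kernel. Then $\partial_Z\varphi$ has the sign of $-s_2$. The heat kernel of a circle decreases strictly with the distance, so $\partial_Y\varphi<0$ for $s_1=\pi/2$ and $\partial_Y\varphi>0$ for $s_1=3\pi/2$. (For odd $k$, alternate rows of $\Gamma$ are shifted by half a period. They contribute with the opposite sign but with a strictly smaller factor in $X$.) These signs hold uniformly, since the rescaled lattices converge for each parity of $k$.
\end{proof}

\section{Controlling the curvature at the singular points}\label{axis}

Let $p_0\in\mathbb T$ be a fixed point of an involution in $D$. For either orientation, let $\omega_1$ be the self-dual form at $p_0$ determined by the tangent plane of $\mathbb T$. Let $\Rp_{11}$ be the corresponding diagonal entry of $\Rp$. The goal of this section is the following result.

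\begin{proposition}\label{curvature}
(a) For every $p\in\mathcal P$, the curvature tensor of $\bar g$ at $p_0$, in a frame adapted to $\mathbb T$, differs from that of the Kottler metric at $r=0$ by $O(|\nabla\bar\xi|(p_0)+e^{-ck})$.

(b) If $\mathcal G(p)=0$ and $k$ is large, then $\Rp_{11}(p_0)>0$.
\end{proposition}

We work on $Z\leq-2\ell$. Let $g_0$ be the Kottler metric obtained from $g_-$ by replacing $e$ with $e-A$, and let $\Delta_0,L_0,\B_0$ be its operators. Put
\[
q(r)=\frac{m\,b(r_-)}{c_-b(r)},\qquad \mathcal L=\Delta_0-4\frac{b'}b\partial_r-q^2 .
\]
For fixed $j\geq0$, let $\psi_j(r)$ be the regular solution of $\mathcal L\psi_j=-jk\psi_j$ with $\psi_j(r_-)=1$. Write $\psi=\psi_0$.

\begin{lemma}\label{riccati}
We have $0\leq\psi'/\psi\leq q$, and $\psi'/\psi=q+O(1)$ for $r\geq r_-/2$. Moreover
\[
\psi(0)\leq e^{-ck},\qquad e^{-q(r_-)|Z|}\leq e^{-ckZ^2}\psi,\qquad C_j^{-1}\psi\leq\psi_j\leq C_j\psi .
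\]
\end{lemma}

\begin{proof}
The function $v_j=\psi_j'/\psi_j$ solves $v_j'+v_j^2+\vartheta v_j=q^2-jk$, where $\vartheta$ is comparable to $1/r$. As $q$ is increasing, comparison gives $ck^2r/(1+kr)\leq v_j\leq q$. Thus $v_j+\vartheta\geq ck$. The equations
\[
(v_0-v_j)'+(v_0+v_j+\vartheta)(v_0-v_j)=jk,\qquad (q-v_0)'+(q+v_0)(q-v_0)=q'+\vartheta v_0
\]
now show that $v_0-v_j$ is bounded, and that $q-v_0$ is bounded for $r\geq r_-/2$. The remaining claims follow by integration, using $q(r_-)-q(r)\geq ck|Z|$.
\end{proof}

For a circle invariant tensor $T$, let $T^0$ be its average in $(x,y)$, and let $T^\perp=T-T^0$. Let $T^{(1)}$ and $T^{(2)}$ be the parts of $T$ which are independent of $y$ and have frequency in $x$ equal to $m$, and at least $2m$, respectively. We denote by $|T|_\ell(r)$ the supremum, over the level $r$, of the $C^{2,1/2}$ norm at scale $\ell$. Write $\bar g=g_0+\eta$ and $g_a=g_0+\eta_a$.

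\begin{lemma}\label{modes}
We have $|\eta^0|_\ell\leq C\ell^{5/4}$, and
\[
|\eta^\perp|_\ell\leq C\ell\psi^{3/4},\qquad |\eta^{(2)}|_\ell\leq C\ell\psi^{3/2},\qquad |\eta^{(1)}|_\ell\leq C\ell^{1/2}\psi .
\]
\end{lemma}

\begin{proof}
The first bound, and $|\eta|_\ell\leq C\ell$, follow from Proposition \ref{nonlinear}. Equation (\ref{eq}) reads
\[
L_0\eta=\delta^*\B_0\eta_a+Q,
\]
where each term of $Q$ is at least quadratic in $(\eta,\eta_a)$ and contains at most two derivatives.

Let $u(r)$ be the root mean square on the level $r$ of one of the three parts of $\eta$. Nonzero frequencies in $y$ are at least $k$, and $k/a(r)\geq(1-o(1))q$. By Kato's inequality, $\Delta_0u\geq Uu-\mathcal S$, where $\mathcal S$ bounds the corresponding part of $2L_0\eta$. In the three cases we may take
\[
U=\tfrac9{10}q^2,\qquad U=3q^2,\qquad U=q^2-Ck .
\]
If $v>0$ and $\Delta_0v\leq(U-\varsigma)v$ with $\varsigma>0$, the maximum principle bounds $u/v$ by its boundary value and $\sup\mathcal S/(\varsigma v)$. By Lemma \ref{riccati} we can use $v=\psi^{3/4}$ and $v=\psi^{3/2}$, with $\varsigma=ck^2$, in the first two cases. In the third we use $v=\psi_j$, with $j$ large and $\varsigma=k$.

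The linear part of $\eta_a$ is annihilated by the flat Bianchi operator. Hence
\begin{equation}\label{bianchi}
|\B_0\eta_a^{(1)}|\leq C\ell(1+k|Z|)e^{-q(r_-)|Z|}\leq C\ell^{1/2}\psi .
\end{equation}
Treating the three cases in order, we find that $\mathcal S/\varsigma$ is bounded by a constant times
\[
\ell|\eta^\perp|_\ell+\ell\psi^{3/4},\qquad \ell^{5/4}|\eta^{(2)}|_\ell+\ell\psi^{3/2},\qquad \ell^{1/4}|\eta^{(1)}|_\ell+\ell^{1/2}\psi .
\]
The Schauder estimates at scale $\ell$ turn the bounds on $u$ into bounds on $|\cdot|_\ell$, and the first term is absorbed in each case.
\end{proof}

\begin{proof}[Proof of Proposition \ref{curvature}]
(a) Near $\mathbb T$, the metric $\bar g$ is exponentially close to $g_0+\eta^0$. For the latter, $\mathbb T$ is flat and totally geodesic, its normal bundle is flat, and rotations about it are isometries. Its curvature along $\mathbb T$ therefore consists of the sectional curvature of the normal plane and of components $R_{aibj}=S_{ab}\delta_{ij}$, with $a,b$ tangent and $i,j$ normal. These are determined linearly by the Ricci tensor. Since $\Ric(\bar g)=\bar g-\delta^*\bar\xi$ there, (a) follows.

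(b) Let $K$ be the generator of the circle action with $e(K)=1$, and let $V=|K|^2$. As $\bar g$ is Einstein, $*(K^\flat\wedge dK^\flat)$ is closed. It is also $G$-invariant, so on our region it equals $d\varpi$ for an invariant function $\varpi$. Each of the Ernst potentials $E=V\pm\varpi$ satisfies
\begin{equation}\label{ernst}
\Delta_{\bar g}E=V^{-1}|dE|^2-2V .
\end{equation}
At $p_0$ we have $\nabla K=0$, by symmetry. The identity expressing $\nabla^2K$ through the curvature then gives, for one of the two signs,
\[
\Rp_{11}(p_0)=-\frac1{2V}\nabla^2E(\mathbf v,\mathbf v),
\]
where $\mathbf v$ is the unit vector tangent to $\mathbb T$ and orthogonal to $K$. So it suffices to prove $\partial_x^2E(p_0)<0$ for both signs.

The parts $E^\perp$, $E^{(1)}$ and $E^{(2)}$ satisfy the bounds of Lemma \ref{modes}, and $\partial_rE^0/V^0=2b'/b+O(\ell^{1/4})$. Up to terms of higher order in $\eta$,
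\[
\Delta_{\bar g}E=\Delta_0E-\langle\eta,\nabla^2E\rangle+\langle\B_0\eta,dE\rangle .
\]
Averaging (\ref{ernst}) gives $\Delta_0E^0=O(1)$, so $\nabla^2E^0=O(1)$. Since $\bar\xi=0$, the bound (\ref{bianchi}) also holds for $\B_0\eta^{(1)}$, with right side $C\ell^{1/2}\psi$. Write $E^{(1)}=\varepsilon(r)\cos mx$. The corresponding part of (\ref{ernst}) now yields
\[
k^{-1}|\mathcal L\varepsilon|\leq C\left(\ell^{1/4}|E^{(1)}|_\ell+\ell^{3/2}\psi+\ell\psi^{3/2}\right).
\]
The barrier $\psi_1$ gives $|E^{(1)}|_\ell\leq C\ell\psi$, as in Lemma \ref{modes}.

Let $r_1=r_--\ell\log\log k$. On $r\leq r_1$ we have $\psi=o(1)$, so the right side above is $o(\ell)\psi$. The same barrier then gives
\[
\frac{\varepsilon(0)}{\psi(0)}=\frac{\varepsilon(r_1)}{\psi(r_1)}+o(\ell).
\]
At $r_1$ we have $E^{(1)}=-2(\Phi\pm\Psi)^{(1)}+O(\ell^{5/4})$. The functions
\[
\Phi+\Psi=2\tilde\varphi+\tfrac14\varphi,\qquad \Phi-\Psi=\tfrac94\varphi
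\]
have only positive poles, all lying where $\cos mx=1$. The coefficient of $\cos mx$ in each of them is therefore at least $c\ell e^{-q(r_-)|Z|}$. By Lemma \ref{riccati}, $\varepsilon(r_1)/\psi(r_1)\leq-c\ell$, and so $\varepsilon(0)\leq-c\ell\psi(0)$.

On $\mathbb T$ the function $E$ does not depend on $y$, and $\cos mx=-1$ at $p_0$. Hence
\[
\partial_x^2E(p_0)=m^2\left(\varepsilon(0)+O(\ell\psi(0)^{3/2})\right)<0. \qedhere
\]
\end{proof}

\section{Obstructions on the Eguchi--Hanson space}\label{eh}

The two lemmas in this section are versions of the first and second obstructions of Biquard \cite{B1,B2}. We prove them in the form that we need.

Let $\mathbf e$ be the Eguchi--Hanson metric on $T^*S^2$, with its usual radial coordinate $\varrho\geq1$. It is $g_{\mathbb R^4}+O(\varrho^{-4})$ at infinity, and $\Delta\varrho^2=8$. Let $\omega_1,\omega_2,\omega_3$ be its parallel self-dual forms. On the sphere $\Sigma=\{\varrho=1\}$, the form $\omega_1$ restricts to the area form and the other two vanish.

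Write $\mathbb R^4=\mathbb C^2$, with K\"ahler form $\omega_1$ and coordinates $(z,z')$. All tensors in this section are even and invariant under the rotations of $z$. We use the following facts \cite{Bartnik,B1}.
\begin{itemize}
\item The decaying kernel of $\Delta_L$ is spanned by three transverse traceless tensors $o_i=O(\varrho^{-4})$, which transform like the $\omega_i$. Thus only $o=o_1$ is invariant.
\item If $-2<d<1$ is not an integer and $f=O(\varrho^{d-2})$ is orthogonal to the $o_i$, then $\Delta_Lh=f$ has a solution $h=O(\varrho^d)$. This also holds for $d=-1$.
\end{itemize}
If moreover $\B f=0$, then $\B h$ is harmonic and decays. So $\B h=0$, and the linearized Ricci tensor of $h$ is $\Ric'(h)=f/2$.

Fix a cutoff $\zeta(\varrho)$, equal to $0$ near $\Sigma$ and to $1$ for $\varrho\geq2$. Let $H$ be a tensor on $\mathbb R^4$ with homogeneous quadratic coefficients, whose flat linearized Ricci tensor is $\Lambda g_{\mathbb R^4}$. Then $\Ric'(\zeta H)-\Lambda\mathbf e=O(\varrho^{-4})$, and we define
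\[
\mathfrak a(H)=\int\langle\Ric'(\zeta H)-\Lambda\mathbf e,\,o\rangle .
\]

\begin{lemma}\label{first}
There is a constant $a_0\neq0$ such that $\mathfrak a(H)=a_0\Rp_{11}(H)$, where $\Rp(H)$ denotes the linearized curvature of $H$.
\end{lemma}

\begin{proof}
When $\Ric=\Lambda g$, we have the Weitzenb\"ock formula
\begin{equation}\label{weitz}
\nabla^*\nabla\Rp+2\Lambda\Rp=2(\Rp)^2+4(\Rp)^{\#},
\end{equation}
where $\#$ denotes the cofactor matrix. With suitable sign conventions, the connection forms $A_i$ of $\Lambda^+$ satisfy
\begin{equation}\label{structure}
dA_1+A_2\wedge A_3=\sum_j\Rp_{1j}\omega_j
\end{equation}
and its cyclic permutations. Both identities remain valid for truncated power series of metrics.

Suppose that $\mathfrak a(H)=0$. Then there is $h=\zeta H+O(\varrho^{-9/5})$ such that $\mathbf e+th$ has Einstein constant $t\Lambda$ modulo $t^2$. Write its curvature as $\Rp=t\mathbf R_0+O(t^2)$. By (\ref{weitz}), $\mathbf R_0$ is harmonic, so it equals its limit $\Rp(H)$ at infinity. Integrating (\ref{structure}) over $\Sigma$ gives $\Rp_{11}(H)=0$. Thus the kernel of $\mathfrak a$ lies in that of the nonzero functional $\Rp_{11}$, and the lemma follows.
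\end{proof}

Let $g_{\mathbb R^4}+H_2+H_4+\cdots$ be the Kottler metric in normal coordinates at a point of $r=0$, with $z$ normal to that surface. Since $\Rp_{11}(H_2)=0$, there is $\tilde h=O(\varrho^{-9/5})$ such that $\Ric'(\zeta H_2+\tilde h)=\mathbf e$. For $g=\mathbf e+t(\zeta H_2+\tilde h)+t^2\zeta H_4$ we then have
\[
\Ric(g)-tg=t^2\mathcal E+O(t^3),\qquad \mathcal E=O(\varrho^{-9/5}),\qquad \B\mathcal E=0 .
\]

\begin{lemma}\label{second}
$\int\langle\mathcal E,o\rangle=-a_0/8$.
\end{lemma}

\begin{proof}
Choose a quadratic tensor $H'$ with $\Lambda=0$ and $\Rp_{11}(H')=1$, and define $s_0$ by $\int\langle\mathcal E,o\rangle+s_0a_0=0$. Adding $t^2(s_0\zeta H'+O(\varrho^{1/5}))$ to $g$, we can arrange that $\Ric(g)=tg$ modulo $t^3$.

In an orthonormal frame of $\Lambda^+$ depending smoothly on $t$, we have $\Rp=t\mathbf R_0+t^2\mathbf R_1+O(t^3)$, with $\mathbf R_0=\operatorname{diag}(0,\frac12,\frac12)$. The smallest eigenvalue is $t^2f+O(t^3)$, where $f=(\mathbf R_1)_{11}$. The $11$-entry of (\ref{weitz}) at order $t^2$ is $\Delta f=-1$; the connection terms are commutators with $\mathbf R_0$ and do not contribute.

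By (\ref{small}), $f-s_0+|z|^2/4$ tends to zero at infinity. The maximum principle then shows that the average of $f$ over $SU(2)$ is $s_0-\varrho^2/8$. In particular, $f$ has mean $s_0-\frac18$ on $\Sigma$.

Now restrict (\ref{structure}) to $\Sigma$. At order $t$ it shows that the leading terms of $A_2$ and $A_3$ are closed, and hence exact, on $\Sigma$. At order $t^2$ it therefore gives $\int_\Sigma f\omega_1=0$. Thus $s_0=\frac18$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{The manifold}
Off its fixed set, $W$ is a circle bundle over a simply connected base, and the fiber is contractible in $W$. So $W$ is simply connected. The fixed set consists of $mk$ spheres and $mk$ points, so $\chi(W)=3mk$. All the isolated points have the same sign. By the signature theorem for circle actions \cite{AS}, we can orient $W$ so that $\tau(W)=-mk$.

Let $M$ be obtained from $W/D$ by replacing each singular point with $T^*S^2$, oriented as in Section \ref{eh}. The group $D$ is generated by elements with fixed points, so $W/D$ is simply connected \cite{Armstrong}, and hence so is $M$. The eta invariant of $\mathbb{RP}^3$ vanishes, and therefore
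\begin{equation}\label{numbers}
\chi(M)=3k+4\left(2-\tfrac12\right)=3k+6,\qquad \tau(M)=-k-4 .
\end{equation}

\subsection{Gluing}
Let $0<t\leq t_+=e^{-\sqrt k}$. From now on $N$ denotes any quantity bounded by a fixed power of $k$, so that $Nt^c\to0$ for every $c>0$.

Near $\mathbb T$ the metrics $\bar g$ converge smoothly to the Kottler metric on local covers, by Proposition \ref{nonlinear} and elliptic regularity. Take normal coordinates at $p_0$, with $z$ normal to $\mathbb T$, on a ball of radius $2\ell^3$. In them $\bar g=g_{\mathbb R^4}+\bar H_2+\bar H_4+\cdots$, with $\bar H_j=H_j+o(1)$. Let $\mathfrak m$ be the sum of $|\bar H_2-H_2|$ and the $C^4$ norm of $\bar\xi$ near $\mathbb T$. Since $P\bar\xi=0$ there, (\ref{gauge}) and Proposition \ref{curvature}(a) give
\begin{equation}\label{mm}
\mathfrak m\leq N|\mathcal G(p)|+Ce^{-ck}.
\end{equation}
In any case $\mathfrak m=o(1)$.

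For a tensor $T$ on $T^*S^2$, let $T_t$ be its image when lengths are multiplied by $\sqrt t$, with pointwise norm unchanged. We rescale $\zeta$ and $\varrho$ accordingly, so that $\varrho\geq\sqrt t$. Near each singular point put
\[
g_t=\mathbf e_t+t\tilde h_t+\zeta(\bar g-g_{\mathbb R^4}).
\]
Cutting off $g_t-\bar g$ on $\ell^3/2\leq\varrho\leq\ell^3$, we obtain a $G/D$-invariant metric $g_t$ on $M$. Let
\[
\mathcal R=\Ric(g_t)-g_t+\delta^*_{g_t}(\zeta\bar\xi)+\mathcal O(\bar{\mathbf c}).
\]
It vanishes for $\varrho\geq\ell^3$, and it is $O(Nt^{19/10})$ in the cutoff region.

Inside, we expand $t^{-1}g_t$ in powers of $t$ and subtract (\ref{eq}). The terms of order $0$ vanish, and those of order $1$ vanish when $\mathfrak m=0$. Outside a compact set, every remaining term contains a factor $\mathbf e-g_{\mathbb R^4}$ or $\tilde h$. Hence
\begin{equation}\label{residual}
\mathcal R=O\left(\mathfrak m\,t^2\varrho^{-4}+t^{19/10}\varrho^{-9/5}\right).
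\end{equation}
On compact sets of the Eguchi--Hanson space, the same expansion gives
\begin{equation}\label{core}
\mathcal R=\Ric'(\zeta(\bar H_2-H_2))_t+O(\|\bar\xi\|_{C^4})+t(\mathcal E_t+o(1)).
\end{equation}

Let $\hat o$ be the product of $o$ with a nonzero radial bump function $\geq0$. We look for $g=g_t+h$, $\mathbf c$ and $\lambda\in\mathbb R$ such that
\begin{gather}
\Ric(g)-g+\delta_g^*\xi+\mathcal O(\mathbf c)+\lambda\hat o_t=0,\label{final}\\
\xi=\zeta\bar\xi+\B_{g_t}h+\kappa'(c_1-\bar c_1),\qquad \Pi h=0,\qquad \int\langle h,\hat o_t\rangle=0.\notag
\end{gather}
Here $\Pi$ is formed with $\B_{\bar g}$, so that $\pi\xi=0$. Extend $\varrho$ by the constant $\ell^3$. We measure $h$ by the weighted H\"older norm $\|h\|=\sup\varrho|h|_2$, the equation by $\sup\varrho^3|\cdot|_0$, and $\lambda$ by $t^{3/2}|\lambda|$, with local norms taken at scale $\varrho$.

\begin{lemma}\label{solve}
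For large $k$, this system has a smooth invariant solution, depending continuously on $(p,t)$, such that
\[
\|h\|+|\mathbf c-\bar{\mathbf c}|+t^{3/2}|\lambda|\leq N\left(\mathfrak m\,t^{3/2}+t^{19/10}\right).
\]
\end{lemma}

\begin{proof}
Consider the weights $h=O(\varrho^{-d})$, with $d\in\{\frac12,1,\frac32\}$. On the Eguchi--Hanson space the linear problem for $(h,\lambda)$ is invertible in these weights, since $\sigma_2$ rules out $o_2$ and $o_3$.

On $(W/D,\bar g)$ the linear problem for $(h,\mathbf c)$ has an inverse of norm at most $N$ in these weights. To see this, solve a Dirichlet problem on the balls of radius $\ell^3$ about the singular points and cut off. Then treat the remainder by Proposition \ref{linear}, whose operator differs from the present one by $o(1)$.

Given a right side on $M$, split it by a cutoff at $\varrho=t^{1/4}$. Solve the inner part on the Eguchi--Hanson space, and cut off the solution at $\varrho=t^{1/8}$. Solve the outer part on the orbifold, and cut off the solution at $\varrho=t^{3/8}$. Using $d=\frac32$ for the first and $d=\frac12$ for the second, the cutoffs produce errors of relative size $Nt^{1/16}$. The differences between the operators produce errors of relative size $Nt^{1/4}$. So the linearization has a right inverse of norm $N$, which is an inverse since the index is zero.

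The quadratic terms are bounded by $Nt^{-1/2}$ times the square of the norm. The lemma now follows from (\ref{residual}) and the contraction principle.
\end{proof}

\subsection{Balancing}
Define $\mathcal G_t(p)$ as we defined $\mathcal G(p)$, using $g$ and $\mathbf c$. Then $|\mathcal G_t-\mathcal G|\leq Nt^{3/2}$. By Proposition \ref{faces}, $\mathcal G_t$ has no zero on $\partial\mathcal P$ and has degree one. At its zeros, (\ref{mm}) gives
\begin{equation}\label{tiny}
\mathfrak m\leq Nt^{3/2}+Ce^{-ck}.
\end{equation}

To compute $\lambda$, pair (\ref{final}) with $o_t$, cut off at $\varrho=\ell^3$. The operator $L_{g_t}$ sends this tensor to $O(Nt^2\varrho^{-4})$, and the terms quadratic in $h$ are $O(\|h\|^2\varrho^{-4})$. With $I=\int\langle\hat o,o\rangle>0$ we obtain
\[
\lambda(I+O(t))=-t^{-2}\int\langle\mathcal R,o_t\rangle+O\left(Nt^{-1/2}\|h\|+Nt^{-2}\|h\|^2\right).
\]
By Lemma \ref{solve}, the last term is $O(N(\mathfrak m t+t^{7/5}))$. By (\ref{residual}), we may use (\ref{core}) and dominated convergence in the integral.

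Consider first a zero of $\mathcal G_{t_+}$. Then $N\mathfrak m=o(t_+)$ by (\ref{tiny}), and Lemma \ref{second} gives
\[
\lambda I=\left(a_0/8+o(1)\right)t_+ .
\]
So, for large $k$, we have $a_0\lambda>0$ at all these zeros.

Now fix such a $k$, and let $p_j$ be zeros of $\mathcal G_{t_j}$ with $t_j\to0$. A subsequence converges to a zero of $\mathcal G$, where $\bar g$ is Einstein and $\bar\xi=0$. Along it, by Lemma \ref{first},
\[
\lambda I\longrightarrow-\mathfrak a(\bar H_2-H_2)=-a_0\Rp_{11}(p_0).
\]
By Proposition \ref{curvature}(b), there is therefore $t_-\in(0,t_+)$ such that $a_0\lambda<0$ at all zeros of $\mathcal G_{t_-}$.

Since the degree is not zero, the Leray--Schauder continuation principle gives a connected set of zeros $(p,t)$ that meets both $t=t_-$ and $t=t_+$. At some point of this set, $\lambda=0$.

\medskip
\noindent{\bf End of the proof.}
At this point $\hat\alpha=\hat\beta=0$, $\pi\xi=0$ and $F(\delta_g^*\xi)=0$. The Bianchi identity gives $\B_g(\delta_g^*\xi+\mathcal O(\mathbf c))=0$. We claim that $\xi$, $c_2$ and $c_3$ vanish. Let $\mathfrak s$ be the sum of $|c_2|$, $|c_3|$, and the norm $\|\xi\|_{2,1}$ taken over $\varrho\geq\ell^3/2$.

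On $\varrho<\ell^3$ we have $P_g\xi=0$, and $\Ric(g)=g-\delta^*_g\xi$ is bounded, by Lemma \ref{solve} and (\ref{tiny}). Thus $\Delta|\xi|\geq-C|\xi|$. Since $\Delta\varrho^2=8+o(1)$, the maximum principle gives $|\xi|\leq N\mathfrak s$ there.

Let $\xi'$ solve $P_{\bar g}\xi'=0$ on the orbifold balls of radius $\ell^3$, with the boundary values of $\xi$. For $\varrho\geq2\sqrt t$ we have $g-\bar g=O(\sqrt t/\varrho)$, so
\[
|P_{\bar g}(\xi-\xi')|\leq N\mathfrak s\sqrt t\,\varrho^{-3}.
\]
The barrier $\sqrt t/\varrho$ gives $|\xi-\xi'|\leq N\mathfrak s\sqrt t/\varrho$. Patch $\xi'$ to $\xi$ on $\ell^3/4\leq\varrho\leq\ell^3/2$, and apply Lemma \ref{vector} to the resulting form on $W$. We get $\mathfrak s\leq N\sqrt t\,\mathfrak s$. So $\mathfrak s=0$, and the claim follows.

Equation (\ref{final}) now says that $\Ric(g)=g$. By (\ref{numbers}), $b_+(M)=k$ and $b_-(M)=2k+4$. Since $M$ has positive scalar curvature and nonzero signature, it is not spin, by Lichnerowicz's theorem. Its intersection form is thus odd and indefinite. By Freedman's theorem \cite{Freedman}, $M$ is homeomorphic to $k\CP\#(2k+4)\CPb$. \hfill$\Box$

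\appendix
\section{The kernel on the instantons}

Here we prove Lemma \ref{kernel}. For Taub-bolt, closely related rigidity statements are proved in \cite{BGL,Nilsson,AA}. The circle invariant part of our argument is a linearized form of the uniqueness proofs of Israel \cite{Israel} and of Mars and Simon \cite{MS}.

Let $K$ generate the circle action, with $e(K)=1$. Both $\tr H$ and $\B H$ are harmonic and decay, so they vanish, and $\Ric'(H)=0$. We may treat separately the circle invariant part of $H$ and the part with zero average. The second is bounded by $C_j\sup|\mathcal L_K^jH|$ on each orbit, for every $j$, so it decays faster than any power of $R$.

\subsection{Taub--NUT}
Write $H=\sum\omega_i\circ\Omega_i$, where the $\omega_i$ are parallel and the $\Omega_i$ are anti-self-dual and harmonic for the Hodge Laplacian. The forms $\delta\Omega_i$ are harmonic and decay, so the $\Omega_i$ are closed. Then $\mathcal L_K\Omega_i=d(\iota_K\Omega_i^\perp)$, where $\Omega_i^\perp$ is the part with zero average. This is anti-self-dual with a rapidly decaying primitive, so it vanishes by Stokes' theorem.

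Thus $\iota_K\Omega_i=du$, where $u=O(R^{1/2})$ determines $\Omega_i$. The equation $d\Omega_i=0$ says that $u/V$ is harmonic on $\mathbb R^3\setminus\{0\}$. So $u/V$ is a combination of $1$ and $1/R$, and $du$ is a multiple of $dV$. The kernel therefore has dimension at most three, which proves the lemma in this case.

\subsection{Taub-bolt: tensors with zero average}
In the rest of the appendix we compute with the metric $g+tH$ modulo $t^2$. For Taub-bolt, $W^+$ has eigenvalues $w,-w/2,-w/2$ with $w>0$. For the perturbed metric, let $w$ be the top eigenvalue. Put $\hat g=w^{2/3}g$ and
\[
\mathcal W=W^+/w=\operatorname{diag}(1,-\tfrac12,-\tfrac12)+t\,\mathcal U,
\]
where $\mathcal U$ is traceless on the plane orthogonal to the top eigenvector.

By conformal invariance, $\mathcal W$ is divergence free for $\hat g$. Hence (see \cite{LeBrun})
\[
\nabla^*\nabla\mathcal W+\tfrac12\mathrm{Scal}\,\mathcal W-6W^+\circ\mathcal W+2\langle W^+,\mathcal W\rangle\,\mathrm{Id}=0,
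\]
all terms being computed with $\hat g$. At $t=0$ the metric $\hat g$ is K\"ahler, with $\mathrm{Scal}=6w^{1/3}$. The traceless part of this equation on the plane above is therefore $\nabla^*\nabla\mathcal U+9w^{1/3}\mathcal U=0$. As $\mathcal U$ decays, $\mathcal U=0$.

Derdzi\'nski \cite{Derdzinski} showed that if an Einstein metric has $W^+$ with a double eigenvalue, then $\hat g$ is K\"ahler and the Hamiltonian field of $w^{1/3}$ is Killing for $g$. His proof is a pointwise computation, so it holds modulo $t^2$. At $t=0$ this field is a nonzero multiple of $K$. Thus $\mathcal L_KH=\delta^*\xi$ for a rapidly decaying $\xi$. Then $P\xi=0$, so $\xi=0$, and $H=0$.

\subsection{Taub-bolt: invariant tensors}
Write the perturbed metric as $Ve^2+V^{-1}\gamma$. Let $\varpi$ be the twist potential, $d\varpi=V^2*_\gamma de$, normalized to vanish on the bolt. The Einstein equations are \cite{Geroch}
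\[
V\Delta_\gamma(V\pm\varpi)=|d(V\pm\varpi)|_\gamma^2,\qquad \Ric(\gamma)=\frac{dV^2-d\varpi^2}{2V^2}.
\]
For any constant $b$, they are also satisfied by the pair $(\hat V,\hat\varpi)$ defined by
\[
(\hat V\pm\hat\varpi)^{-1}=(V\pm\varpi)^{-1}\mp b .
\]
At $t=0$, one of the values $b=\pm\frac23$ gives $\hat\varpi=0$ and $\hat V=\frac34(R-R_0)/(R+R_0)$. Put $\hat V=e^{2u}$.

The variation of $\hat\varpi/\hat V$ solves $\Delta f=4|du|^2f$, as do $\hat V$ and $\hat V^{-1}$. It is bounded and has a limit at infinity. After subtracting a multiple of $\hat V$ it is $o(\hat V^{-1})$ at both ends, so it vanishes by the maximum principle. Letting $b$ depend on $t$, we may therefore assume $\hat\varpi=0$. Then $\Delta u=0$ and $\Ric(\gamma)=2du^2$.

Let $v=|du|^{1/2}$. Bochner's formula gives $\Delta v=|du|^2v$, up to terms quadratic in the tangential gradient of $v$ and in the traceless second fundamental form of the level sets of $u$. These terms are $O(t^2)$. The functions $e^{\pm u}$ solve the same equation, and at $t=0$
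\begin{equation}\label{levels}
v=C_1e^{-u}-C_2e^{u}
\end{equation}
with positive constants. The variation of the difference of the two sides of (\ref{levels}) has a limit at infinity. It is $o(e^{-u})$ at the bolt, because the value of $e^uv$ there is determined by the period of $K$. As before, it is a multiple of $e^u$. So (\ref{levels}) holds modulo $t^2$ if we let $C_2$ depend on $t$.

The level sets of $u$ are now equidistant spheres of constant mean curvature. By the Codazzi equation their traceless second fundamental forms are divergence free, and hence zero. Together with the Gauss equation, this gives
\[
\gamma=v^{-4}du^2+(4C_1C_2v^2)^{-1}g_{S^2}
\]
up to a diffeomorphism.

We have $V=\hat V/(1-b^2\hat V^2)$ and $de=-4b*du$. The flux of $de$ is fixed, so $b/C_2$ does not vary. At infinity $\hat V\to C_1/C_2$ and $V\to1$, so neither $b$ nor $C_2$ varies. Thus $\gamma$, $V$ and $de$ change only by a diffeomorphism. It follows that $H=\delta^*\xi$ away from the bolt, with $\xi$ circle invariant.

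It remains to identify $\xi$. The identity $\nabla^2\xi=\mathrm{Rm}*\xi+\nabla H$ shows that $\xi$ extends smoothly across the bolt. Since $\mathrm{Rm}=O(R^{-3})$, it also shows that $\xi=O(R)$, and that $\nabla\xi$ converges at the rate $R^{-1/2}$ to a constant skew tensor. This tensor annihilates $K$. After subtracting a rotational Killing field, we have $\xi=O(R^{1/2})$.

As $P\xi=0$, the components of $\xi$ have flat Laplacian $O(R^{-5/2})$, so they converge at infinity. By the maximum principle, $\xi$ is a combination of $K^\flat$ and the $df_i$. This proves Lemma \ref{kernel}. \hfill$\Box$

\end{document}
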